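\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,parskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title{Surfaces in $\PP^3$ with asymptotically all Picard numbers\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Picard numbers of surfaces of degree $d$ in $\PP^3$ with rational double points.
In every positive characteristic, we prove that Igusa's bound $\rho\leq b_2$ is asymptotically sharp as $d\to\infty$.
In fact every value up to $b_2-O(d^{5/2})$ occurs, subject over $\bar\F_p$ only to the parity condition predicted by the Tate conjecture.
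\end{abstract}

\section{Introduction}

Which Picard numbers occur for the surfaces of a given degree $d$ in $\PP^3$?
Following Sch\"utt \cite{S1}, we allow a surface $Y\subset\PP^3$ to have rational double points, and we consider the Picard number $\rho(X)$ of its minimal resolution $X$.
The ground field $k$ is algebraically closed.
Over $\C$, the known restriction is Lefschetz' bound
\begin{equation}\label{eq:Lef}
\rho(X)\leq h^{1,1}=\tfrac13\,(2d^3-6d^2+7d).
\end{equation}
In characteristic $p>0$, its place is taken by Igusa's bound
\begin{equation}\label{eq:Igusa}
\rho(X)\leq b_2=d^3-4d^2+6d-2.
\end{equation}
The two basic questions are how close $\rho(X)$ can come to these bounds, and whether there are gaps below the maximum.
For complex quintics, both were settled in \cite{S1}, \cite{S2}.
Here we answer both questions asymptotically in every positive characteristic, with no congruence condition on $d$.

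\begin{Theorem}\label{thm}
Let $q\geq 3$ be a power of $p$ and $d\geq q^2+6q$.
There is a surface of degree $d$ in $\PP^3$ over $\bar\F_p$ with only $A_{q-1}$ singularities whose minimal resolution $X$ satisfies
\[
\rho(X)>\Big(1-\frac1q\Big)(d-q)^3.
\]
In particular, for fixed $p$ the largest Picard number in degree $d$ is asymptotic to $b_2$ as $d\to\infty$.
\end{Theorem}

Our main result is that nothing is missing below the top range.

\begin{Theorem}\label{thm2}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $d,r$ be positive integers with
\[
r\leq d^3-10^8\,p^{3/2}\,d^{5/2}.
\]
If $k=\bar\F_p$, assume that $r\equiv d \bmod 2$.
Then there is a surface of degree $d$ in $\PP^3_k$, with at most rational double points of type $A$, whose minimal resolution has Picard number exactly $r$.
\end{Theorem}

By \eqref{eq:Igusa}, the leading term $d^3$ is best possible. We have not tried to optimise the error term.
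The parity condition over $\bar\F_p$ is necessary if the Tate conjecture holds, and the surfaces that we obtain over $\bar\F_p$ do satisfy the conjecture.

The proof has two parts.
In Section \ref{s:NL} we give a Noether--Lefschetz criterion which asks a linear system to separate points, but not tangent vectors.
In Section \ref{s:insep} we construct inseparable linear systems whose general member has a prescribed, very large number of exceptional curves.
Sections \ref{s:large} and \ref{s:small} combine the two.

We do not decide whether \eqref{eq:Igusa} is attained exactly in every degree.
Our construction has no analogue over $\C$, and it leaves open whether \eqref{eq:Lef} is attained for any $d\geq7$.

\section{Picard numbers of surfaces in $\PP^3$}

We start by recalling earlier results and the sources of our methods.

Over $\C$, surfaces attaining \eqref{eq:Lef} are known only for $d\leq 6$; see Beauville's survey \cite{B}.
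The first maximal quintic is due to Sch\"utt \cite{S1}, who later showed that quintics realise all values from $1$ to $45$ \cite{S2}.
Yu and Zhu recently found a smooth quintic with $\rho=43$ \cite{YZ}.
In arbitrary degree one can use Hirzebruch's construction, described for quintics in \cite{S1}.
The cyclic cover of $\PP^2$ of degree $d$ branched along $d$ general lines has $\binom d2$ singularities of type $A_{d-1}$.
This gives $\rho>d(d-1)^2/2$, about half of $b_2$.

In characteristic $p$, equality in \eqref{eq:Igusa} is known for degrees which are tied to $p$.
By Shioda and Katsura \cite{SK}, the Fermat surface of degree $d\geq4$ prime to $p$ has $\rho=b_2$ exactly when some power of $p$ is congruent to $-1$ modulo $d$.
For recent double planes with $\rho=b_2$ in characteristic $2$, see Koll\'ar \cite{Ko}.

The closest predecessors of our surfaces are the Zariski surfaces $z^p=f(x,y)$, studied at length by Blass and Lang \cite{BL}.
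For general $f$ of degree $p$, the critical points of $f$ give $p^2-3p+3$ singularities of type $A_{p-1}$, and these account for $\rho=b_2$.
More generally one may consider equations $F(x_0,x_1,x_2,x_3^q)=0$ with $q$ a power of $p$.
However, the multiplicity of such a surface at $[0,0,0,1]$ is congruent to $d$ modulo $q$.
Rational double points therefore force $d\equiv 0,1,2 \bmod q$.
To reach all degrees, we replace $x_0,x_1,x_2$ by three general forms whose degrees are congruent to $d$ modulo $q$.
One of these degrees then serves as a coarse parameter for the Picard number. Prescribed $A_{2q-1}$ singularities provide the fine one.

Singularities only give a lower bound for $\rho$.
For the upper bound we use monodromy, as in Deligne's proof of Noether's theorem \cite[Exp.~XIX]{SGA}.
The usual argument with Lefschetz pencils does not apply directly, as all our surfaces are singular and the singular points move.
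Instead we follow Katz \cite{K1}, \cite{K2}, who determines monodromy groups from the fourth moment of point counts.
The passage to fields of transcendence degree one uses the Frattini argument of Serre \cite[\S10.6]{Se} and Terasoma \cite{T}.

\section{Monodromy}\label{s:NL}

Let $Y\subset\PP^3$ be a surface of degree $d\geq4$ with only rational double points.
We write $\mu(Y)$ for the number of exceptional curves on its minimal resolution $X$.
Since $K_X$ is the pull-back of $\OO(d-4)$ and $H^i(\OO_X)=H^i(\OO_Y)$, we have $b_1(X)=b_3(X)=0$, and Noether's formula gives the value of $b_2(X)$ in \eqref{eq:Igusa}.

Fix a prime $\ell\neq p$.
Pull-back identifies $H^2(Y,\Q_\ell(1))$ with the orthogonal complement of the exceptional curves in $H^2(X,\Q_\ell(1))$, and it is an isomorphism in the other degrees.
Let $V(Y)\subset H^2(Y,\Q_\ell(1))$ be the orthogonal complement of the hyperplane class.
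This is a non-degenerate quadratic space of dimension $b_2-1-\mu(Y)$.
We have $\rho(X)\geq 1+\mu(Y)$, with equality if $V(Y)$ contains no non-zero divisor class.
If $Y$ is defined over $\F_Q$, then
\begin{equation}\label{eq:count}
\#Y(\F_Q)=Q^2+Q+1+Q\,\tr(\Frob_Q\mid V(Y)).
\end{equation}

\begin{Proposition}\label{prop:NL}
Let $L$ be a vector space of forms of degree $d$ in $\bar\F_p[x_0,\dots,x_3]$ with the following properties.
\begin{enumerate}
\item[(a)] There is a finite set $Z\subset\PP^3$ such that any four distinct points outside $Z$ impose independent conditions on $L$.
\item[(b)] Some non-zero element of $L$ is divisible by $x_0x_1x_2x_3$.
\item[(c)] A general element of $L$ defines a surface $Y$ with only rational double points and $\mu(Y)=\mu$, where $n=b_2-1-\mu\geq3$.
\end{enumerate}
Let $k\supset\bar\F_p$ be algebraically closed. If $k=\bar\F_p$, assume that $n$ is even.
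Then every dense open subset of $L$ defined over $\bar\F_p$ has a $k$-point for which $\rho(X)=1+\mu$.
\end{Proposition}

After shrinking the given open set $U\subset L$, we may assume that (c) holds throughout $U$ and that the spaces $V(Y)$ form a lisse sheaf on $U$.
We descend $L$, $Z$ and $U$ to a finite field. The sheaf is then pure of weight zero.
Denote its fibre by $V$, and let $\Pi_0\subset\Pi\subset\mathrm O(V)$ be the images of the geometric and the arithmetic fundamental group of $U$.
Let $G$ be the Zariski closure of $\Pi_0$ over $\bar\Q_\ell$. It is reductive by \cite[3.4.1]{D}.

\begin{Lemma}\label{lem:SO}
The group $G$ contains $\mathrm{SO}(n)$.
\end{Lemma}

\begin{proof}
We first compute the fourth moment.
Choose $F\in L(\F_Q)$ uniformly at random.
By (a), the events $F(x)=0$ for $x\in\PP^3(\F_Q)\setminus Z$ have probability $1/Q$, and any four of them are independent.
The number of these events which occur has mean $Q^2+Q+O(1)$ and variance $\sigma^2=Q^2+O(Q)$.
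Its fourth central moment is at most $3\sigma^4+\sigma^2$.
Discarding the non-negative terms with $F\notin U$, we obtain from \eqref{eq:count}
\[
Q^{-\dim L}\sum_{F\in U(\F_Q)}\tr(\Frob_Q\mid V(Y_F))^4\leq 3+o(1)\qquad(Q\to\infty).
\]
By the trace formula and \cite[3.3.1]{D}, the left-hand side is the trace of $\Frob_Q$ on the $G$-coinvariants of $V^{\otimes4}$, up to $O(Q^{-1/2})$.
The eigenvalues on this space have absolute value $1$, so they all tend to $1$ along a suitable sequence of fields $\F_Q$.
Hence the space of $G$-invariants in $V^{\otimes4}$ has dimension at most $3$.
It has dimension exactly $3$, as this is already so for $\mathrm O(n)$.

Larsen's alternative \cite[Thm.~1.1.6]{K1} states that a reductive subgroup of $\mathrm O(n)$, $n\geq3$, with this property is finite or contains $\mathrm{SO}(n)$.
Moreover $G$ acts irreducibly, because $(\dim\mathrm{End}_G V)^2\leq3$.

Suppose that $G$ is finite.
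Its centraliser in $\mathrm O(n)$ is $\{\pm1\}$, so its normaliser is finite, and so is $\Pi$.
Thus for every $F\in U(\F_Q)$, the eigenvalues of Frobenius on $H^2(Y_F,\Q_\ell)$ are $Q$ times roots of unity.
The zeta function of $Y_F$ is therefore congruent to $(1-T)^{-1}$ modulo $p$.
On the other hand, Katz' congruence formula \cite[Exp.~XXII, 3.1]{SGA} gives
\[
Z(Y_F,T)^{-1}\equiv(1-T)\,\det\big(1-T\Frob_Q\mid H^2(Y_F,\OO)\big)\mod p.
\]
So Frobenius is nilpotent on $H^2(Y_F,\OO)$.
This space is identified with $H^3(\PP^3,\OO(-d))$, of dimension $g=\binom{d-1}3$, and the $g$-th iterate of the absolute Frobenius is
\[
\eta\mapsto F^{p^g-1}\eta^{p^g}.
\]
Its vanishing is a closed condition on $F$. Hence Frobenius is nilpotent on $H^2(Y_F,\OO)$ for every non-zero $F\in L$.

Now take $F$ as in (b), and let $W\subset Y_F$ be the tetrahedron $x_0x_1x_2x_3=0$.
The restriction $H^2(Y_F,\OO)\to H^2(W,\OO)$ is surjective, as $\dim Y_F=2$, and it commutes with Frobenius.
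But Frobenius fixes the generator $(x_0x_1x_2x_3)^{-1}$ of $H^2(W,\OO)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:NL}]
First let $k=\bar\F_p$, so that $n$ is even.
There is an integer $M\geq 1$ such that every root of unity of degree at most $n$ over $\Q_\ell$ has order dividing $M$.
Since $n$ is even, the function $\gamma\mapsto\det(\gamma^M-1)$ does not vanish identically on $\mathrm{SO}(n)$.
By Lemma \ref{lem:SO}, it is non-zero on a non-empty open subset of $\Pi$, stable under conjugation.
By Chebotarev's theorem, this subset contains the Frobenius element of a closed point of $U$.
For the corresponding surface, no eigenvalue of Frobenius on $V(Y)$ is a root of unity.
Hence $V(Y)$ contains no non-zero divisor class, and $\rho(X)=1+\mu$.
This also verifies the Tate conjecture for $X$.

Now let $k\neq\bar\F_p$.
The Frattini subgroup $\Phi$ of the compact $\ell$-adic Lie group $\Pi_0$ is open \cite[\S10.6]{Se}.
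It defines a connected finite \'etale cover of $U$.
By Bertini's irreducibility theorem \cite[Thm.~6.3]{J}, the cover stays connected over $C\cap U$ for a general affine line $C\subset L$ over $\bar\F_p$.
So the fundamental group of $C\cap U$ surjects onto $\Pi_0/\Phi$, and hence onto $\Pi_0$.
Let $Y$ be the geometric generic fibre over $C$.
An open subgroup of $\Pi_0$ fixes all divisor classes in $V(Y)$.
Its Zariski closure contains $\mathrm{SO}(n)$, so these classes are zero and $\rho(X)=1+\mu$.
Finally, an algebraic closure of $\bar\F_p(C)$ embeds into $k$, and this base change does not alter the Picard number.
\end{proof}

\section{Inseparable linear systems}\label{s:insep}

In this section we work over $k=\bar\F_p$ and construct the linear systems to which Proposition \ref{prop:NL} will be applied.
Fix a power $q\geq3$ of $p$ and integers $a,b$ with
\[
a\equiv b\equiv d \bmod q,\qquad 1\leq a\leq q,\qquad a\leq b.
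\]
Choose general forms $A_0,A_1,A_2$ of degrees $a,a,b$.
Consider the products
\[
A^\alpha H^q=A_0^{\alpha_0}A_1^{\alpha_1}A_2^{\alpha_2}H^q,\qquad \alpha_i\geq0,
\]
where $H$ is any form.
Let $S_e$ be the span of those of degree $e$ with $|\alpha|\equiv0 \bmod q$, and let $L_e$ be the span of those of degree $e$ with $|\alpha|\equiv1 \bmod q$.
Then $S_eS_{e'}\subset S_{e+e'}$ and $S_eL_{e'}\subset L_{e+e'}$.

\begin{Proposition}\label{prop:sys}
Let $e\geq0$ be a multiple of $q$ and $\nu$ an integer such that
\begin{equation}\label{eq:cond}
d\geq 2e+qa+b+5q,\qquad 0\leq\nu\leq\dim S_e.
\end{equation}
Then there is a subspace $L\subset L_d$ with properties (a) and (b) whose general element defines a surface $Y$ with only $A_{q-1}$ and $A_{2q-1}$ singularities.
Exactly $\nu$ of them have type $A_{2q-1}$, and
\[
\mu(Y)=\Big(1-\frac1q\Big)(d-a)^2(d-b)+\nu.
\]
\end{Proposition}

The rest of this section contains the proof.

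\subsection*{Local coordinates}

Near a point $x\in\PP^3$, we regard forms as functions by means of an affine chart.
We write $j_x(F)=(F(x),dF(x))\in k^4$ for the $1$-jet.
The rank of the three vectors $j_x(A_i)$ does not depend on the chart, since the degrees of the $A_i$ agree modulo $p$.
Forms of any positive degree realise all $1$-jets at $x$.
The $3\times4$ matrices of rank at most $2$ have codimension $2$, and those of rank at most $1$ have codimension $6$.
So for general $A_i$, the rank is $3$ outside a closed set $\Sigma$ of dimension at most $1$, and it is $2$ on $\Sigma$.
Furthermore the $A_i$ have only finitely many common zeroes. Put
\[
\Omega=\PP^3\setminus(\Sigma\cup\{A_0=0\}).
\]
For $x\in\Omega$, the functions
\[
u=A_1/A_0-(A_1/A_0)(x),\qquad v=A_2/A_0-(A_2/A_0)(x)
\]
have independent differentials at $x$.
We complete them to local coordinates $u,v,t$ and set
\[
T=t^q,\qquad R_x=k[[u,v,T]]\subset k[[u,v,t]].
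\]
Let $\m_x$ be the maximal ideal of $R_x$.
The ring $R_x$ contains all $q$-th powers.
Hence, for any $m$, it contains the elements of $S_m$ and the quotients $F/A_0$ with $F\in L_m$.

Given $F=\sum A^\alpha H_\alpha^q\in L_d$, let $F_i$ be the formal derivative of this expression with respect to $A_i$.
The forms $F_0,F_1,F_2$ have degrees $d-a$, $d-a$, $d-b$.
As $|\alpha|\equiv1 \bmod p$, we have
\begin{equation}\label{eq:jet}
F=\sum F_iA_i,\qquad dF=\sum F_i\,dA_i.
\end{equation}
For $x\in\Omega$ and $f=F/A_0$, this gives $f_u=F_1$, $f_v=F_2$, $f_t=0$, and an equality of ideals
\begin{equation}\label{eq:ideal}
(F_0,F_1,F_2)=(f,f_u,f_v)\subset k[[u,v,t]].
\end{equation}

\subsection*{The linear system}

Choose points $P_1,\dots,P_\nu\in\Omega$ which impose independent conditions on $S_e$.
Then there are $s_1,\dots,s_\nu\in S_e$ with $s_i(P_j)\neq0$ exactly when $i=j$. We define
\[
L=\{F\in L_d\,;\ F/A_0\in\m_{P_i}^2\text{ for }i=1,\dots,\nu\}.
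\]
Put $d'=d-2e-2q$, so that $d'\geq qa+b+3q$ by \eqref{eq:cond}.

\begin{Lemma}\label{lem:many}
\begin{enumerate}
\item[(i)] For every point $x\notin\{P_1,\dots,P_\nu\}$, there is $s\in S_{e+q}$ with $s(x)\neq0$ and $s^2L_{d'}\subset L$.
\item[(ii)] For every $x\in\Omega$ and $m\in\{1,2\}$, there is $F'\in L_{d'}$ with $F'/A_0\equiv uv+T^m \bmod \m_x^3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), it suffices to find $s$ vanishing at all $P_i$, but not at $x$.
If $s_i(x)\neq0$ for some $i$, take $s=s_i\,l^q$ for a linear form $l$ with $l(P_i)=0\neq l(x)$.
Otherwise take any linear form $l$ with $l(x)\neq0$, and put $s=(l^e-\sum c_is_i)\,l^q$ for suitable constants $c_i$.

For (ii), we use the elements
\[
A_0H^q,\quad A_1H^q,\quad A_2H^q,\quad A_0^{q-1}A_1A_2H^q
\]
of $L_{d'}$. In each case $\deg H\geq3$.
Since $u^q,v^q\in\m_x^3$, the class of $H^q$ modulo $\m_x^3$ is a polynomial in $T$ of degree at most $2$, and all such polynomials occur.
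After division by $A_0$, these elements therefore span all products of $1,u,v,uv$ with $1,T,T^2$ modulo $\m_x^3$.
\end{proof}

Let $Z$ consist of the $P_i$ and the common zeroes of $A_0,A_1,A_2$.
Given $x\notin Z$, choose $s$ as in (i) and $j$ with $A_j(x)\neq0$.
The elements $s^2A_jH^q\in L$ have $\deg H\geq3$. So they can be made to vanish at any three further points without vanishing at $x$.
This proves (a).
For $j=0$ we even have $\deg H\geq4$, and we may take $H$ divisible by $x_0x_1x_2x_3$.
This proves (b).

\subsection*{Singularities}

Let $x\notin\{P_1,\dots,P_\nu\}$.
By \eqref{eq:jet}, the space $j_x(L)$ lies in the span of the $j_x(A_i)$.
This span equals $j_x(L_{d'})$, and multiplication by the unit $s^2$ from Lemma \ref{lem:many} is injective on jets.
So $j_x(L)$ is the whole span.
Being singular at $x$ thus imposes two conditions on $L$ if $x\in\Sigma$, and three conditions otherwise.
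As $\dim\Sigma\leq1$ and $\dim(\PP^3\setminus\Omega)=2$, a general member $Y=\{F=0\}$ is smooth outside $\Omega$.

For a singular point $x\in\Omega$ and $f=F/A_0\in R_x$, consider the following open conditions:
\begin{enumerate}
\item[(0)] the quadratic part of $f(u,v,0)$ has two distinct linear factors;
\item[(1)] the coefficient of $T$ in $f$ is non-zero.
\end{enumerate}
Suppose that $x$ is not one of the $P_i$.
By Lemma \ref{lem:many} with $m=1$, some element $s^2F'\in L$ is singular at $x$ and satisfies (0) and (1).
The elements which are singular at $x$ and violate (0) or (1) hence have codimension at least $4$ in $L$.
It follows that a general $F$ satisfies (0) and (1) at all its singular points other than the $P_i$.

At $P_i$, every $F\in L$ has $f\in\m_{P_i}^2$. Here we replace (1) by the open condition
\begin{enumerate}
\item[(2)] the quadratic part of $f(u,v,T)$ defines a smooth conic.
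\end{enumerate}
Take $F'$ as in Lemma \ref{lem:many} (ii) with $x=P_i$ and $m=2$, and a linear form $l$ with $l(P_i)\neq0$.
Then $(s_i\,l^q)^2F'$ lies in $L$ and satisfies (0) and (2) at $P_i$. So the same holds for a general $F$.

Under (0), the Hessian of $f$ with respect to $u,v$ is invertible, also in characteristic $2$.
The splitting lemma with parameter $T$ gives generators $u',v',T$ of $\m_x$ with
\[
f=u'v'+h(T).
\]
The order $m$ of $h$ is $1$ under (1) and $2$ under (2).
Now $u',v',t$ are formal coordinates on $\PP^3$, and $h(T)$ is a unit times $t^{mq}$.
Thus $Y$ has a singularity of type $A_{mq-1}$ at $x$.
The ideal \eqref{eq:ideal} is $(u',v',t^{mq})$, of colength $mq$.

It remains to find the number $N$ of $A_{q-1}$ singularities.
By \eqref{eq:jet}, every common zero of $F_0,F_1,F_2$ is a singular point of $Y$, and hence lies in $\Omega$.
So \eqref{eq:ideal} and B\'ezout's theorem give
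\[
qN+2q\nu=(d-a)^2(d-b).
\]
Consequently
\[
\mu(Y)=(q-1)N+(2q-1)\nu=\Big(1-\frac1q\Big)(d-a)^2(d-b)+\nu.
\]
This proves Proposition \ref{prop:sys}. \qed

\section{Large Picard numbers}\label{s:large}

Theorem \ref{thm} is the case $b=a$, $e=\nu=0$ of Proposition \ref{prop:sys}.
Indeed \eqref{eq:cond} holds because $a\leq q$ and $d\geq q^2+6q$, and we have $\rho(X)\geq1+\mu(Y)$.
The asymptotic statement follows by letting first $d$ and then $q$ tend to infinity. \qed

In this case Proposition \ref{prop:NL} also provides exact values.
Table \ref{tab} lists some of them, with $a=b=1$. All occur over $\bar\F_p$ and exceed the complex bound \eqref{eq:Lef}.

\begin{table}[ht]
\[
\begin{array}{cccccc}
\hline
p & d & \text{singularities} & \text{bound \eqref{eq:Lef}} & \rho & b_2\\
\hline
2 & 25 & 3456\,A_3 & 9225 & 10369 & 13273\\
3 & 55 & 17496\,A_8 & 104995 & 139969 & 154603\\
5 & 31 & 5400\,A_4 & 18011 & 21601 & 26131\\
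7 & 43 & 10584\,A_6 & 49407 & 63505 & 72367\\
\hline
\end{array}
\]
\caption{Picard numbers between the bounds of Lefschetz and Igusa}\label{tab}
\end{table}

We turn to Theorem \ref{thm2}.
Its hypothesis implies $d>10^{16}$ and $b_2-r\geq3$.
Moreover $b_2\equiv d \bmod 2$.
By Proposition \ref{prop:NL}, it therefore suffices to find a linear system with (a) and (b) whose general member has only singularities of type $A$ and $\mu(Y)=r-1$.

In this section we assume $r\geq d^3/50$. Write $r=(1-\tau)d^3$, so that
\[
10^8\,p^{3/2}d^{-1/2}\leq\tau\leq 49/50.
\]
Let $q$ be the power of $p$ with $3/\tau\leq q<3p/\tau$, and put $\varepsilon=27\cdot10^{-16}$.
Then $q>3$ and $q^3\tau<27p^3/\tau^2\leq\varepsilon d$. Using $q\tau\geq1$, we obtain
\begin{equation}\label{eq:q}
q^3\tau\leq\varepsilon d,\qquad q^2\leq\varepsilon d,\qquad q\leq\varepsilon\tau d.
\end{equation}
The integer $a$ is determined by $d$ and $q$. We have to choose $b$, $\nu$ and $e$.

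For $b\equiv d \bmod q$, consider the integer
\[
\mu_0(b)=\Big(1-\frac1q\Big)(d-a)^2(d-b).
\]
We have $\mu_0(d)=0$, while \eqref{eq:q} gives
\[
\mu_0(a)\geq d^3\Big(1-\frac1q-\frac{3q}d\Big)\geq d^3\Big(1-\frac\tau3-3\varepsilon\tau\Big)\geq r.
\]
Hence there is $b\equiv d \bmod q$ with $b>a$ and $\mu_0(b)<r\leq\mu_0(b-q)$.
We set $\nu=r-1-\mu_0(b)$. Then
\begin{equation}\label{eq:nu}
0\leq\nu<qd^2.
\end{equation}
From $r\leq\mu_0(b-q)\leq d^2(d-b+q)$ we get $b\leq\tau d+q$. In particular
\[
b\leq2\tau d\qquad\text{and}\qquad b\leq 0.99\,d.
\]
Let $e$ be a multiple of $q$ with $d/400\leq e\leq d/300$.
The first condition in \eqref{eq:cond} holds, since
\[
2e+qa+b+5q\leq d/150+0.99\,d+6\varepsilon d\leq d.
\]
For the second condition, consider the monomials
\[
M_{ij}=A_0^{2q-i-j}A_1^iA_2^j,\qquad 0\leq i<q,\quad 0\leq j\leq\frac1{2000\,\tau}.
\]
Here $j<q$, and there are at least $q/(2000\tau)$ pairs $(i,j)$.
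The degree of $M_{ij}$ is divisible by $q$ and at most $2q^2+jb\leq d/500$.
Thus $M_{ij}H^q\in S_e$ for all forms $H$ of a certain degree, which is at least $d/(2000q)$.
At a point of $\Omega$, the functions $(A_1/A_0)^i(A_2/A_0)^j$ with $0\leq i,j<q$ are linearly independent over $k[[u^q,v^q,t^q]]$.
So the subspaces $\{M_{ij}H^q\}$ of $S_e$ form a direct sum. By \eqref{eq:q},
\[
\dim S_e\geq\frac q{2000\,\tau}\cdot\frac16\Big(\frac d{2000\,q}\Big)^3
=qd^2\cdot\frac{d}{96\cdot10^{12}\,q^3\tau}\geq qd^2.
\]
In view of \eqref{eq:nu}, Proposition \ref{prop:sys} applies and gives $\mu(Y)=\mu_0(b)+\nu=r-1$.
This proves Theorem \ref{thm2} for $r\geq d^3/50$.

\section{Smaller Picard numbers}\label{s:small}

For $r<d^3/50$, ordinary nodes in general position are enough.
Put $\nu=r-1$ and $e=\lfloor d/2\rfloor-3$. As $d\geq400$, we have
\[
\binom{e+3}3\geq\frac{(d-5)^3}{48}\geq\frac{d^3}{50}>\nu.
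\]
Hence there are points $P_1,\dots,P_\nu$ imposing independent conditions on the forms of degree $e$.
Let $L$ be the space of all forms of degree $d$ which vanish to order at least two at each $P_i$.

As in Lemma \ref{lem:many} (i), for any further point $x$ there is a form $s$ of degree $e+1$ vanishing at all $P_i$, but not at $x$.
Then $L$ contains $s^2H$ for every form $H$ of degree $d-2e-2\geq4$.
This gives (a) and (b).
It also shows that a singularity at $x$ imposes four conditions on $L$, so a general member is smooth away from the $P_i$.

Next take $s$ of degree $e+1$ vanishing at all the points except $P_i$, and let $H$ vanish to order two at $P_i$.
The elements $s^2H\in L$ realise every quadratic part at $P_i$.
So the tangent cone of a general member at $P_i$ is the cone over a smooth conic.
Thus $Y$ has exactly $\nu$ singularities, all of type $A_1$, and $\mu(Y)=r-1$.
By Proposition \ref{prop:NL}, the proof of Theorem \ref{thm2} is complete. \qed

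\end{document}
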